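\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\serve}{\mathrm{serve}}
\newcommand{\on}{\mathrm{on}}
\newcommand{\off}{\mathrm{off}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\pen}{\bar\pi}

\begin{document}

\title{A $(1+1/e+\eps)$-Approximation for Prize-Collecting Steiner Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the \emph{prize-collecting Steiner tree} problem (PCST) we buy a tree containing a root and pay a penalty for each vertex that it misses. The best published approximation ratio is $1.7994$, far above the ratio $\ln 4+\eps\approx1.386$ known for the problem without penalties. We give a deterministic algorithm for PCST with ratio $1+1/e+\eps$, which is below $1.368$ for small $\eps$. The algorithm is Lagrangian-multiplier preserving up to an additive $\eps\cdot\opt$. The proof has two parts. First, every tree with prizes admits two cost-sharing vectors whose totals differ by at most the cost of the tree; they define a local search that handles one scale of costs. Second, a scale can be removed from an instance by contracting its profitable regions and folding the remaining small prizes into the edge costs, with a total error of $O(\eps)\cdot\opt$ over all scales.
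\end{abstract}

\section{Introduction and Background}

An instance of the prize-collecting Steiner tree problem (PCST) consists of a connected graph $G=(V,E)$, edge costs $c\ge0$, a root $r$, and vertex prizes $\pi\ge0$ with $\pi_r=0$. For a subgraph $H$, let $\pi(H)$ be the total prize of its vertices and let $\pen(H)=\pi(V)-\pi(H)$ be its \emph{penalty}. We seek a tree $T$ containing $r$ that minimizes $\cost(T)=c(T)+\pen(T)$, and we write $\opt$ for the minimum. The unrooted version is handled by trying every root. The Steiner tree problem is the case in which all positive prizes are very large.

For Steiner tree, Robins and Zelikovsky~\cite{RZ} obtained the ratio $1+\frac12\ln3+\eps$, and Byrka et al.~\cite{BGRS} obtained $\ln4+\eps$; see also~\cite{GORZ,TZ}. Progress on PCST has been slower. Bienstock et al.~\cite{BGSW} gave a $3$-approximation. Goemans and Williamson~\cite{GW} gave a $2$-approximation that is \emph{Lagrangian-multiplier preserving} (LMP): its tree satisfies
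\[ c(T)+2\pen(T)\le2\cdot\opt. \]
Archer et al.~\cite{ABHK} reached $1.9672$ and Ahmadi et al.~\cite{AGHJM} reached $1.7994$. Both combine the algorithm of~\cite{GW} with a Steiner tree subroutine, and neither is LMP with its ratio.

K\"onemann et al.~\cite{KOPRSV} studied how much harder penalties make a network design problem. For Steiner \emph{forest}, they showed that penalties raise the integrality gap of the cut relaxation from $2$ to at least $9/4$, and that LMP algorithms based on this relaxation lose a factor of at least $4$. For trees, they observed that the cut relaxation shows no such separations, although the best known ratios differ, both between Steiner tree and PCST and between LMP and non-LMP algorithms. They also ruled out a direct iterative rounding approach to PCST.

\paragraph{Our contributions.}
We bring the ratio for PCST below the best published ratio for Steiner tree.

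\begin{theorem}\label{thm:main}
For every fixed $\eps>0$ there is a deterministic polynomial-time algorithm for PCST that returns a tree $T$ with
\[ c(T)+\Bigl(1+\frac1e\Bigr)\pen(T)\le\Bigl(1+\frac1e+\eps\Bigr)\opt. \]
\end{theorem}

This has the form of an LMP guarantee except for the term $\eps\cdot\opt$; we do not obtain an exact LMP algorithm. The comparison is with the integer optimum, as it must be, since the cut relaxation has gap $2$. The exact integrality gap for prize-collecting Steiner forest, left open in~\cite{KOPRSV}, is not determined here.

The constant comes from a statement about a single tree. Let $Q$ be a tree with edge costs $c$, vertex prizes $p$, a designated \emph{top} vertex, and an \emph{opening cost} $\mu\ge0$. Given $X\subseteq V(Q)$, call the vertices outside $X$ \emph{sources}. We may buy edges of $Q$, and we may pay $\mu$ to make the top vertex a source. We then pay $p_v$ for each $v\in X$ that is not connected to a source. Let $\serve(X)$ be the least total payment.

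\begin{theorem}\label{thm:shares}
Let $\hat c=c(Q)+\mu$. One can compute a number $L\ge0$ and vectors $0\le w\le\bar w\le p$ such that
\[ \serve(X)\le\min\{\bar w(X),\,L+w(X)\}\qquad\text{for all }X\subseteq V(Q), \]
and
\[ L+w(V(Q))\le\hat c,\qquad \bar w(V(Q))-w(V(Q))\le\hat c. \]
\end{theorem}

Section~\ref{sec:shares} proves Theorem~\ref{thm:shares}. Section~\ref{sec:local} uses it in a local search that covers vertices by trees of constant size. A vertex taken over by a newer tree acts as a source for the older ones. If it ends up unconnected, its penalty pays for the damage, because $\bar w\le p$.

Trees of constant size do not suffice by themselves, since an optimal tree may pay for a long path with many tiny prizes. Section~\ref{sec:phase} deals with this by removing one scale of costs and prizes at a time. Section~\ref{sec:scales} chooses the scales and proves Theorem~\ref{thm:main}.

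Several ingredients have precedents. Local search with a harmonic-type potential is due to Traub and Zenklusen~\cite{TZ}, building on~\cite{BGRS,GORZ}. The number $L$ plays the role of the \emph{loss} of~\cite{KZ,RZ}, and our logarithmic potential mirrors the calculation in~\cite{RZ}. Merging a region and keeping its unspent prize follows~\cite{GW}. A scale-by-scale set cover view of Steiner tree appears in~\cite{CKT}. We also use shifting~\cite{HM} and tree partitions in the style of Frederickson~\cite{Fr}. As black boxes we need only the $2$-approximation of~\cite{GW} and the polynomial-time algorithm for Steiner tree with a constant number of terminals~\cite{DW}.

\paragraph{Notation.}
We assume that $\eps$ is small and $1/\eps$ is an integer. Fix a rational $\beta\in[1+1/e,\,1+1/e+\eps]$ and put
\[ p=\beta\pi,\qquad \val(H)=c(H)+\beta\pen(H). \]
The number of components of $H$ is $\kappa(H)$. All constants hidden by $O(\cdot)$ are independent of $\eps$.

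\section{Two Cost Shares on a Tree}\label{sec:shares}

We call the vertices of $Q$ \emph{terminals}. Root $Q$ at its top vertex and add an edge of cost $\mu$ above it; buying this edge corresponds to paying the opening cost. The resulting tree can be built from one-vertex trees, each carrying one terminal, by two operations.
\begin{itemize}
\item An \emph{extension} adds an edge of cost $\ell$ above the top vertex. The new top carries no terminal.
\item A \emph{join} identifies the top vertices of two trees.
\end{itemize}
For a tree occurring in this construction, we write $V$ for its terminal set, $c$ for its cost, and $P=p(V)-c$.

We may assume that $P\ge0$ throughout. Otherwise, consider an extension that first produces $P<0$. Delete the tree it produces and put $w=\bar w=p$ on its terminals, which then pay their own penalties. This removes more from $\hat c$ than it adds to the total of $w$, and it adds nothing to $\bar w-w$. Repeat as long as necessary. If nothing is left, take $L=0$.

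Define a number $h$ for each tree. It is $0$ for a single terminal, and it increases by $\ell$ under an extension. For a join of two trees, numbered so that $h_1\le h_2$, it is
\[ h=\max\{h_1,\ h_2-P_1\}. \]

\subsection{Schemes}

Let $X\subseteq V$, and regard the terminals outside $X$ as sources. Let $\off(X)$ be the least cost of edges and penalties needed to serve $X$. Let $\on(X)$ be the same quantity when the top vertex is an additional source. Let $\out(X)$ be the same as $\off(X)$, except that the top vertex must also be connected to a source; thus $\out(V)=\infty$. We have $\on\le\off\le\out$ and $\off(X)\le p(X)$.

Under an extension, $\on$ and $\out$ increase by at most $\ell$, and $\off$ is unchanged. For a join,
\[ \on\le\on_1+\on_2,\qquad\off\le\off_1+\off_2,\qquad\out\le\min\{\out_1+\on_2,\ \on_1+\out_2\}. \]

Let $s\ge0$ and $t\in[0,\infty]$. An \emph{$(s,t)$-scheme} is a pair $(C,w)$ with $C\ge0$, $0\le w\le p$ and $C+w(V)\ge c+s$, such that every $X\subseteq V$ satisfies one of the following, where $A=C+w(X)$:
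\[ \text{(N)}\ \ \on(X)\le A-s;\qquad\qquad\text{(R)}\ \ \off(X)\le A\ \text{ and }\ \out(X)\le A+t. \]
In case (N), an amount $s$ is left over for the way up. In case (R), the set $X$ is served internally and a source can be offered at the top for an extra $t$. In both cases $\on(X)\le A$. An $(s,t)$-scheme is also an $(s,t')$-scheme for every $t'\ge t$.

\begin{claim}\label{cl:rules}
Schemes can be combined as follows.
\begin{enumerate}[(i)]
\item An $(s+\ell,t)$-scheme is an $(s,t+\ell)$-scheme for the extension by $\ell$.
\item Adding $\ell$ to $C$ turns an $(s,t)$-scheme into an $(s,t)$-scheme for the extension by $\ell$.
\item Adding $x\ge0$ to $C$ turns an $(s,t)$-scheme into an $(s+x,t)$-scheme.
\item Suppose that two trees have an $(s_1,t_1)$-scheme and an $(s_2,t_2)$-scheme. Let $0\le s\le s_1+s_2$, and suppose that $s_i\ge\min\{s,t_j,P_i\}$ whenever $\{i,j\}=\{1,2\}$. Then the sum of the two schemes is an $(s,t)$-scheme for the join. Here $t$ is the maximum of $\min\{t_1,t_2\}$ and the numbers $t_j-P_i$ for those $i$ with $s_i<s$.
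\end{enumerate}
\end{claim}
\begin{proof}
Parts (i)--(iii) follow directly from the definition. In (iv), if both sides satisfy (N), so does the join, and likewise for (R). Suppose that side $i$ satisfies (N) and side $j$ satisfies (R). Then $\on\le A-s_i$ and $\out\le A-s_i+t_j$.

If $s_i\ge s$, we have (N). If $s_i\ge t_j$, then $\off\le\out\le A$ and we have (R). In the remaining case, $P_i\le s_i<s$. Then $C_i+w(V_i)\ge p(V_i)$, and $w\le p$ gives
\[ C_i+w(X\cap V_i)\ge p(X\cap V_i)\ge\off_i(X\cap V_i). \]
Hence $\off\le A$ and $\out\le A+t_j-P_i$, which is (R).
\end{proof}

\subsection{Constructing Both Schemes Together}

The first scheme has $C=0$, and its total may exceed what is needed by some waste $W$. The second scheme has no waste but a positive $C$. The point is that $W+C\le c$.

\begin{claim}\label{cl:induction}
For every tree in the construction and every $S\in[0,P]$ there is an $(S,h)$-scheme $(0,\bar w)$ with the following properties. Write $\bar w(V)=c+S+W$. Call an $(s,t)$-scheme $(C,w)$ \emph{lean} if $w\le\bar w$ and $C+w(V)=c+s$. Then (a) holds, and at least one of (b1) and (b2) holds.
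\begin{enumerate}
\item[(a)] For every $s\in[0,S]$ there is a lean $(s,0)$-scheme with $C\le c-W$.
\item[(b1)] There is a lean $(0,\infty)$-scheme with $C\le c-W-(h+S)/2$.
\item[(b2)] For every $s\in[0,S]$ there is a lean $(s,h)$-scheme with $C\le c-W-h$.
\end{enumerate}
\end{claim}
\begin{proof}
We use induction along the construction. For a single terminal, take $\bar w=S$, $w=s$ and $C=0$. Then (a) and (b2) hold.

For an extension by $\ell$, apply the induction hypothesis with $S+\ell$ and keep $\bar w$, using rule (i). The quantities $W$, $h+S$ and $c-h$ are the same for both trees. So (a) and (b1) carry over by rule (ii), and (b2) carries over by rule (i).

Now consider a join with $h_1\le h_2$, and let
\[ m_1=\min\{S,h_2,P_1\},\qquad m_2=\min\{S,h_1,P_2\}. \]
We will choose $S_i\in[m_i,P_i]$ with $\omega:=S_1+S_2-S\ge0$ and apply the induction hypothesis to side $i$ with $S_i$. By rule (iv), the two vectors $\bar w$ together form an $(S,h)$-scheme, with $W=W_1+W_2+\omega$. Either of (b1) and (b2) gives a lean $(0,\infty)$-scheme for side $i$ with
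\begin{equation}\label{eq:zero}
C_i\le c_i-W_i-\tfrac12\bigl(h_i+\min\{h_i,S_i\}\bigr).
\end{equation}

\smallskip\noindent\emph{Case 1: $m_1+m_2\ge S$.}
Take $S_i=m_i$. Then $S_2\le h_1\le h_2$. Since $S_1\le h_2$ and $S_1\le P_1$, we have $S_1+h\le h_1+h_2$. Also $\omega\le\min\{S_1,S_2\}\le\min\{h_1,S_1\}$. Adding these two inequalities and rearranging gives
\[ \omega+\tfrac12(h+S)\le\tfrac12\bigl(h_1+\min\{h_1,S_1\}\bigr)+\tfrac12(h_2+S_2). \]
Thus the sum of the two schemes in~\eqref{eq:zero} proves (b1).

For (a), let $s_1=\min\{s,S_1\}$. Join the $(s_1,0)$-scheme from (a) on side $1$ with the scheme~\eqref{eq:zero} on side $2$. This gives a lean $(s_1,0)$-scheme. Use rule (iii) to add $s-s_1\le S-S_1=S_2-\omega$. The result has
\[ C\le c-W_1-W_2-\tfrac12(h_2+S_2)+S_2-\omega\le c-W. \]

\smallskip\noindent\emph{Case 2: $m_1+m_2<S$.}
Since $S\le P_1+P_2$, we can choose $S_i\in[m_i,P_i]$ with $\omega=0$. For (a), write $s=s_1+s_2$ with $0\le s_i\le S_i$ and join the two schemes from (a).

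Suppose that some side $j$ satisfies (b2) and has $h_j\ge h$. Let $i$ be the other side, and put $s_i=\min\{s,S_i\}$ and $s_j=s-s_i\le S_j$. Join the $(s_i,0)$-scheme from (a) with the $(s_j,h_j)$-scheme from (b2). Rule (iv) applies because $S_i\ge m_i$, and it gives $t\le\max\{0,h_j-P_i\}\le h$. As $C\le c-W-h_j$, this proves (b2).

Otherwise side $2$ satisfies (b1), since $h_2\ge h$. If side $1$ satisfies (b1) too, the sum of the two schemes proves (b1). If it does not, then $h_1<h$, so $h=h_2-P_1$ and $h_2+S_2\ge h+S$. Then (b1) for side $2$ and~\eqref{eq:zero} for side $1$ prove (b1).
\end{proof}

To prove Theorem~\ref{thm:shares}, apply Claim~\ref{cl:induction} to the whole tree with $S=0$, and let $(L,w)$ be the scheme from (a). Here $\serve(X)\le\on(X)$, so both bounds on $\serve(X)$ hold. Moreover $L+w(V)=c$ and $\bar w(V)-w(V)=W+L\le c$. The induction is constructive, so the proof is complete.

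\section{Local Search at One Scale}\label{sec:local}

An instance is \emph{$\Lambda$-separated} if all edge costs and all positive prizes are at least $\Lambda>0$. Fix such an instance and a scale $\lambda\ge\Lambda$, and put
\[ k=\eps^{-2},\qquad\eta=3k\lambda,\qquad\mu=\eta/\eps. \]
A \emph{tile} is a subtree $Q$ of $G$, possibly a single vertex, with $c(Q)\le k^2\lambda$ and the following two properties.
\begin{enumerate}[(T1)]
\item $p(Q)\ge c(Q)+\mu$.
\item For all disjoint nonempty $Y_1,Y_2\subseteq V(Q)$, some subtree $R$ of $Q$ meets both sets and satisfies $c(R)-p\bigl(V(R)\setminus(Y_1\cup Y_2)\bigr)\le\eta$.
\end{enumerate}
A tile has at most $k^2\lambda/\Lambda$ edges. So if $\lambda/\Lambda$ is bounded, we can enumerate all tiles in polynomial time. The \emph{clusters} are the vertex sets of the components of the union of all tiles.

\subsection{Prices}

Apply Theorem~\ref{thm:shares} to each tile $Q$, with an arbitrary top vertex and opening cost $\mu$, and write $\delta=\bar w-w$. Let $\varphi(x)=x$ for $x\le L$ and $\varphi(x)=L+L\ln(x/L)$ for $x>L$, with $\varphi=0$ if $L=0$. This function is concave and nondecreasing. For $U\subseteq V(Q)$ define
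\[ f_Q(U)=\min\{\bar w(U),L+w(U)\},\qquad\Phi_Q(U)=w(U)+\varphi(\delta(U)). \]
By Theorem~\ref{thm:shares},
\begin{equation}\label{eq:potential}
\Phi_Q(V(Q))\le\hat c+L\ln(\hat c/L)\le(1+1/e)\,\hat c\le\beta\,(c(Q)+\mu).
\end{equation}

The algorithm maintains a list $Q_1,Q_2,\dots$ of tiles, initially empty. A vertex is \emph{owned} by the last listed tile containing it. Let $U_i$ be the set owned by $Q_i$. An unowned vertex has \emph{price} $\alpha_v=p_v$. A vertex $v\in U_i$ has price
\[ \alpha_v=w_v+\delta_v\min\{1,L/\delta(U_i)\}, \]
using the data of $Q_i$; if $\delta(U_i)=0$, the price is $w_v$. Thus $0\le\alpha\le p$ and $\alpha(U_i)=f_{Q_i}(U_i)$.

As long as some tile $Q$ has $\alpha(Q)>\beta(c(Q)+\mu)+\mu$, we append it to the list and update the prices. Consider the potential $\sum_i\Phi_{Q_i}(U_i)+p(\text{unowned vertices})$. By concavity of $\varphi$, removing $V(Q)$ from the old terms lowers it by at least $\alpha(Q)$. By~\eqref{eq:potential}, the whole step therefore lowers it by more than $\mu$. So there are at most $p(V)/\mu$ steps, and at the end
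\begin{equation}\label{eq:localopt}
\alpha(Q)\le\beta(c(Q)+\mu)+\mu\qquad\text{for every tile }Q.
\end{equation}

\subsection{Each Cluster Pays for Itself}

\begin{claim}\label{cl:realize}
Every cluster $K$ has $\alpha(K)\ge\mu$. For every $A\subseteq K$ we can find a nonempty connected subgraph $F$ of $G[K]$ that contains $A$ and satisfies
\[ c(F)+p(K\setminus V(F))\le\alpha(K)+2\eta|A|. \]
\end{claim}
\begin{proof}
Start with the empty subgraph $F$, and process the listed tiles in $K$ from last to first. We maintain
\[ c(F)+\mu\kappa(F)+p(O\setminus V(F))\le\alpha(O), \]
where $O$ is the set owned by the processed tiles.

When we reach $Q_i$, the set $X=V(Q_i)\setminus V(F)$ consists of $U_i$ and a set $B\subseteq O\setminus V(F)$. Take a solution attaining $\serve(X)$, and add to $F$ its components that contain a source. This creates a new component of $F$ only if the solution pays the opening cost. The left-hand side increases by at most
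\[ \serve(X)-p(B)\le f_{Q_i}(U_i\cup B)-p(B)\le f_{Q_i}(U_i)=\alpha(U_i), \]
where we used $w\le\bar w\le p$. So the invariant is maintained. Since unowned vertices have price $p_v$, at the end the invariant also holds with $K$ in place of $O$.

Next, while some tile in $K$ is disjoint from $F$, add it to $F$. By (T1) the invariant persists. Now $F$ meets every tile in $K$. In particular it is nonempty, so $\alpha(K)\ge\mu$.

Add the missing vertices of $A$ as isolated vertices. As $2\eta\le\mu$, we have
\[ Z:=c(F)+2\eta\kappa(F)+p(K\setminus V(F))\le\alpha(K)+2\eta|A|. \]
While $F$ is disconnected, we reduce $\kappa(F)$ without increasing $Z$.

Suppose that a tile meets two components. Apply (T2), taking for $Y_1$ its vertices in one of these components and for $Y_2$ its other vertices in $F$. Adding $R$ reduces $\kappa(F)$ and lowers $Z$ by at least $\eta$.

Otherwise each tile meets exactly one component. As the tiles of $K$ have a connected union, two tiles that meet different components share a vertex $v\notin V(F)$. Add $v$ as an isolated vertex, which raises $Z$ by at most $2\eta$. Then apply the previous step to each of the two tiles in turn.
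\end{proof}

\section{Removing One Scale}\label{sec:phase}

Let $I$ be a $\Lambda$-separated instance with optimal tree $Q^*$. For the analysis, define
\[ \Psi(\lambda)=\min\bigl\{c(F)+\lambda\kappa(F)+\pi(V(Q^*)\setminus V(F))\ :\ F\text{ a subforest of }Q^*\bigr\}. \]
Let $N(\lambda)$ be the number of components of a fixed minimizer. Call a vertex \emph{prized} if its prize is positive.

\begin{theorem}\label{thm:phase}
Let $\lambda\ge\Lambda$. For fixed $\eps$ and bounded $\lambda/\Lambda$, we can compute a $\lambda$-separated instance $I'$ with root $r$, in time polynomial in $\pi(V)/\lambda$ and the size of $I$. Let $D\ge0$ be the amount by which the total prize decreases. Then the following hold.
\begin{enumerate}[(i)]
\item Every subgraph $H'$ of $I'$ containing $r$ can be lifted in polynomial time to a subgraph $H$ of $I$ containing $r$, with $\kappa(H)\le\kappa(H')$ and $\val(H)\le\val(H')+\beta D$.
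\item If $I$ has $q$ prized vertices, then $I'$ has at most $q$ new vertices and at most $\min\{q,\beta D/\mu\}$ prized vertices.
\item $\opt(I')\le\opt(I)-D+O(\eps)\bigl(D+\Psi(\lambda)\bigr)+O(\eps^{-3})\,\lambda\,\bigl(N(\lambda)+1\bigr)$.
\end{enumerate}
\end{theorem}

\subsection{An Uncrossing Step}

Two parts of a solution may try to collect the same prize. The next claim resolves this when prizes are not denser than costs. Its proof uses the following elementary fact, proved in the appendix.

\medskip\noindent\textbf{Fact A.} \emph{A tree with vertex weights at most $\theta$ and total weight at least $\theta$ is a union of edge-disjoint subtrees, called pieces. Each vertex can be assigned to a piece containing it so that every piece receives weight in $[\theta,3\theta]$.}
\medskip

If the total weight is less than $\theta$, we regard the whole tree as one piece.

\begin{claim}\label{cl:uncross}
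Let $R$ be a tree with edge costs $c$ and vertex weights $0\le y\le\theta$, and let $0\le\gamma<1$. Suppose that $c(B)\ge(1-\gamma)y(S)$ whenever $B$ is a subtree of $R$, $S\subseteq V(B)$ and $\theta\le y(S)\le3\theta$. Let $Z_1,\dots,Z_j$ be nonempty vertex sets with union $Z$. After renumbering these sets, we can find subtrees $R_2,\dots,R_j$, called links, with the following properties.
\begin{enumerate}[(i)]
\item $R_i$ has one end in $Z_i$, one end in $Z_1\cup\dots\cup Z_{i-1}$, and no other vertex in $Z$. Either its ends are leaves, or it is a single vertex.
\item The union $H$ of the links satisfies $c(H)-y(V(H)\setminus Z)\le c(R)-(1-\gamma)y(R)+6\theta j$.
\end{enumerate}
\end{claim}
\begin{proof}
Split $R$ by Fact A. Suppose that $Z_1,\dots,Z_{i-1}$ have been reached. If a reached set and an unreached set share a vertex, that vertex is the next link.

Otherwise take a shortest sequence of pieces, consecutive ones intersecting, in which the first meets a reached set and the last meets an unreached set. The inner pieces avoid $Z$. If the sequence has one piece, the link is a minimal path in it from a reached set to an unreached set. If it is longer, the first piece meets only reached sets and the last meets only unreached sets. The link then consists of the inner pieces and, in each end piece, a minimal path from the adjacent piece of the sequence to $Z$.

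All weight assigned to inner pieces is counted in $y(V(H)\setminus Z)$. There are at most $2(j-1)$ end pieces, each of weight at most $3\theta$. Every other piece is unused and costs at least $1-\gamma$ times its weight, unless it is the only piece and has weight below $\theta$. Summing gives (ii).
\end{proof}

\subsection{The New Instance}

\paragraph{Step 1: clusters.}
Run the local search of Section~\ref{sec:local}. For each cluster $K$, add a \emph{hub} $x_K$, joined to every vertex of $K$ by an edge of cost $2\eta$. Give it the prize $\pi(K)-\alpha(K)/\beta$, rounded down to a multiple of $\lambda$, and set the prizes in $K$ to zero. Prized vertices of $I$ that lie in no cluster are called \emph{loose}. Each has prize less than $\mu$, since otherwise it would be a tile by itself.

\paragraph{Step 2: dense loose sets.}
Suppose that a set $S$ of loose vertices with $\mu\le\pi(S)\le3\mu$ is contained in a tree of cost at most $\pi(S)$ in the current graph. Add a hub of prize zero, joined to $S$ by edges of cost zero, and set the prizes in $S$ to zero. These vertices are no longer loose. Repeat until no such set exists.

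Let $G^\circ$ be the resulting graph. Let $\pi^\circ$ be equal to $\pi$ on the remaining loose vertices and zero elsewhere. Every tree in $G^\circ$ satisfies the hypothesis of Claim~\ref{cl:uncross} with $y=\pi^\circ$, $\theta=\mu$ and $\gamma=0$. By Fact A, every tree $R$ in $G^\circ$ also has $c(R)-\pi^\circ(R)\ge-\mu$.

\paragraph{Step 3: folding prizes into costs.}
The graph of $I'$ is the complete graph on $V(G^\circ)$, with costs
\begin{equation}\label{eq:newcost}
c'(uv)=12\mu+\min\{c(R)-\pi^\circ(S)\}.
\end{equation}
The minimum is over all sets $S$ of loose vertices with $\pi^\circ(S)\le3\mu/\eps$ and all trees $R$ in $G^\circ$ that contain $S\cup\{u,v\}$. The hubs $x_K$ keep their prizes, and all other prizes are zero. We denote these prizes by $\pi'$.

\medskip
The sets $S$ in Steps 2 and 3 have bounded size, so both steps take polynomial time. Since $c'\ge11\mu$, the instance $I'$ is $\lambda$-separated.

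Call the clusters and the sets chosen in Step 2 \emph{patches}. They are disjoint, and each contains a prized vertex. Each lowers the total prize by at least $\mu/\beta$; for clusters this is Claim~\ref{cl:realize}. So there are at most $\beta D/\mu$ patches, which gives Theorem~\ref{thm:phase}(ii). Note also that $\pi^\circ(G^\circ)\le D$.

\subsection{Lifting Solutions}

We prove Theorem~\ref{thm:phase}(i) by undoing the three steps. It suffices to show that neither the number of components nor the quantity ``cost minus $\beta$ times collected prize'' increases.

To undo Step 3, we build a subgraph $H$ of $G^\circ$, treating the components of $H'$ in turn. For each component, add one of its vertices to $H$ if that vertex is not yet present. Then traverse a spanning tree of the component, so that each edge $uv$ has $u\in V(H)$ when it is reached. If $v\in V(H)$, do nothing. Otherwise, let $R$ attain the minimum in~\eqref{eq:newcost}. Apply Claim~\ref{cl:uncross} to $R$ with the two sets $V(H)\cap V(R)$ and $\{v\}$, and add the link to $H$. This increases $c(H)-\pi^\circ(H)$ by at most
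\[ c(R)-\pi^\circ(R)+12\mu\le c'(uv). \]
In the end $V(H)\supseteq V(H')$, $\kappa(H)\le\kappa(H')$ and $c(H)-\pi^\circ(H)\le c'(H')$, as required.

Undo the rounds of Step 2 in reverse order. If $H$ contains the hub of $S$, replace it by the tree found in that round. The tree costs at most $\pi(S)$ and collects the restored prize $\pi(S)$.

Finally, suppose that $H$ contains a hub $x_K$, with neighbor set $A$ in $H$. Replace the hub and its edges by the subgraph $F$ from Claim~\ref{cl:realize}. This is valid because
\[ c(F)-p(F)\le2\eta|A|-\bigl(p(K)-\alpha(K)\bigr)\le2\eta|A|-\beta\pi'(x_K). \]

\subsection{The Optimum Decreases}

We now prove Theorem~\ref{thm:phase}(iii). Let $F^*$ be the minimizer for $\Psi(\lambda)$, with $N=N(\lambda)$ components. The prizes in $F^*$ will be collected through hubs, and those on the rest of $Q^*$ through the new edge costs.

\paragraph{Cutting $F^*$ into blocks.}
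Every edge of $F^*$ costs at most $\lambda$, since otherwise we could delete it. Make each component $\Gamma$ of $F^*$ subcubic by splitting vertices along edges of cost zero, so that each prize sits on a leaf. We use a second elementary fact from the appendix.

\medskip\noindent\textbf{Fact B.} \emph{A subcubic tree $\Gamma$ with edge costs at most $\lambda$ is a union of edge-disjoint subtrees, called segments, each of which costs at most $k\lambda$ and shares at most two vertices with the others. The segments can be partitioned into $O(1+c(\Gamma)/(k^2\lambda))$ connected groups, called blocks, of at most $k$ segments each.}
\medskip

Let $b$ be the total number of blocks. Since $\mu/(k^2\lambda)=3\eps$,
\begin{equation}\label{eq:blocks}
\mu b=O\bigl(\eps^{-3}\lambda N+\eps\,c(F^*)\bigr).
\end{equation}
Deleting a segment from $F^*$ adds at most one component. By optimality of $F^*$, the cost of a segment therefore exceeds the prize on its leaves by at most $\lambda$. For a block, let $Q$ be the corresponding subtree of $Q^*$, and let $\pi_Q$ be the prize on the leaves of the block. Then $c(Q)\le k^2\lambda$ and $c(Q)\le\pi_Q+k\lambda$.

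The tree $Q$ satisfies (T2). Indeed, take a shortest sequence of segments of the block, consecutive ones intersecting, that leads from $Y_1$ to $Y_2$. The inner segments avoid $Y_1\cup Y_2$, so their costs exceed their prizes by at most $k\lambda$ in total. The end segments cost at most $2k\lambda$ together.

If $Q$ is not a tile, then (T1) fails, so $\beta\pi_Q<c(Q)+\mu\le\pi_Q+k\lambda+\mu$. Hence $\pi_Q$ and $c(Q)$ are both $O(\mu)$. If $Q$ is a tile, it lies in a cluster. By~\eqref{eq:localopt}, the vertices whose prizes make up $\pi_Q$ then contribute at least $\pi_Q-c(Q)-2\mu$ to $\pi(K)-\alpha(K)/\beta$.

Let $Y$ be the set of hubs of those clusters that contain a block which is a tile. Then $|Y|\le b$. Since $\pi_v-\alpha_v/\beta\ge0$ for all $v$, and rounding loses at most $\lambda$ per hub,
\begin{equation}\label{eq:hubprize}
\pi'(Y)\ge\pi(F^*)-c(F^*)-O(\mu b).
\end{equation}

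For each component $\Gamma$ of $F^*$ we form a connected subgraph of $G^\circ$, called its \emph{core}. It consists of the blocks of $\Gamma$ that are not tiles, the hubs of the other blocks, and the edges from these hubs to the vertices where their blocks meet other blocks. There are $O(b)$ such edges overall, so the cores cost $O(\mu b)$ in total. Every vertex of $\Gamma$ either lies in the core or is joined to it by a hub edge.

\paragraph{Connecting the cores.}
Let $\bar Q$ be obtained from $Q^*$ by contracting each component of $F^*$ to a vertex of prize zero. Every subtree $B$ of $\bar Q$ has $\pi(B)\le c(B)+\lambda$, since adding $B$ to $F^*$ creates at most one new component. So Claim~\ref{cl:uncross} applies to $\bar Q$ with $y=\pi$, $\theta=\lambda/\eps$ and $\gamma=\eps$.

As the sets $Z_i$, take each contracted vertex by itself, the image of $r$, and the image of each patch that meets $Q^*$. Their number is $j\le N+1+\beta D/\mu$. The links correspond to subtrees of $Q^*$, and the prized vertices in them outside $Z$ are loose.

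Take the links, the cores, the root, and the hubs of these patches. For each end of each link, at most three hub edges attach it to the core, hub or root that represents its set $Z_i$. The result is a connected subgraph of $G^\circ$. As $\theta\le\eta$, a spanning tree $Q^\circ$ of it contains $Y\cup\{r\}$ and satisfies
\begin{equation}\label{eq:Qcirc}
c(Q^\circ)-\pi^\circ(Q^\circ)\le c(\bar Q)-(1-\eps)\pi(\bar Q)+O(\eta j+\mu b).
\end{equation}

\paragraph{Passing to $I'$.}
If $Q^\circ$ is the single vertex $r$, let $Q'=Q^\circ$. Otherwise, split $Q^\circ$ by Fact A with weights $\pi^\circ$ and $\theta=\mu/\eps$. There are at most $1+\eps D/\mu$ pieces, and each has an edge.

Mark the vertices of $Y\cup\{r\}$, all vertices shared by two pieces, and two vertices of each piece. Within each piece, also mark the branching vertices of the subtree spanned by its marked vertices. These subtrees then split into $O(b+1+\eps D/\mu)$ paths between consecutive marked vertices.

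Attach each remaining branch of a piece to a path of that piece which it touches. Give each prize assigned to the piece to one of the resulting trees that contains its vertex. Each of these trees, with its prizes, is a candidate in~\eqref{eq:newcost} for the two ends of its path. The corresponding edges of $I'$ connect all marked vertices. So $I'$ has a tree $Q'$ containing $Y\cup\{r\}$ with
\begin{equation}\label{eq:Qprime}
c'(Q')\le c(Q^\circ)-\pi^\circ(Q^\circ)+O\bigl(\mu(b+1)+\eps D\bigr).
\end{equation}

We have $\eta j\le\eta(N+1)+\beta\eps D$ and $c(F^*)+\pi(\bar Q)\le\Psi(\lambda)$. Combining these with~\eqref{eq:blocks}--\eqref{eq:Qprime} gives
\[ c'(Q')-\pi'(Q')\le c(Q^*)-\pi(Q^*)+O(\eps)\bigl(D+\Psi(\lambda)\bigr)+O(\eps^{-3})\lambda(N+1). \]
Adding the total prize of $I'$, which is $\pi(V)-D$, proves (iii). This completes the proof of Theorem~\ref{thm:phase}.

\section{Choosing the Scales}\label{sec:scales}

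We will apply Theorem~\ref{thm:phase} a logarithmic number of times, so we cannot afford an error of $\eps\cdot\opt$ each time. The next claim lets us charge the error of a phase to the prize removed in that phase and the next.

\begin{claim}\label{cl:psi}
For every subgraph $H$ containing $r$ and every $\lambda\ge0$,
\[ \Psi(\lambda)\le4\,\cost(H)+4\lambda\,\kappa(H). \]
\end{claim}
\begin{proof}
Let $z=\cost(H)$, $t=\kappa(H)$ and $Y=V(H)\cap V(Q^*)$. Let $R\subseteq E(Q^*)$ be a cheapest edge set such that $H\cup R$ connects $Y$, and choose it inclusionwise minimal. After the components of $H$ are contracted, $R$ is a tree whose leaves are contracted vertices. So $R$ splits into at most $2t$ paths whose inner vertices lie outside $H$ and have degree two in $R$.

The component of $r$ in $H\cup R$ has cost at most $c(R)+z+\pen(Q^*)$, penalty included. By optimality of $Q^*$, the forest $Q^*-R$ has edge cost at most $z$.

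Let $Y^+=Y\cup V(R)$. Consider an inner vertex $x$ of one of the paths, such that the component of $x$ in $Q^*-R$ contains another vertex of $Y^+$. Join $x$ to the nearest such vertex by a path in that component, of cost $d_x$, whose inner vertices avoid $Y^+$. Traversing each component of $Q^*-R$ by an Euler tour shows that $\sum_xd_x\le2z$.

Adding this path to the contracted tree closes a cycle. The cycle contains the whole subpath of $R$ from $x$ to one end of the path through $x$. Deleting that subpath keeps $Y$ connected, so the subpath costs at most $d_x$ by the choice of $R$.

Add all these subpaths to $Q^*-R$, and keep only the components that meet $Y$. The resulting forest has edge cost at most $3z$ and misses prize at most $z$ in $Q^*$. If $R$ is empty, the forest is connected. Otherwise each of its components contains an end of one of the paths, so there are at most $4t$ components.
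\end{proof}

\subsection{The Algorithm}

Let $n=|V|$. Use~\cite{GW} to compute a solution of cost $M$ with $\opt\le M\le2\,\opt$, and return it if $M=0$. Reduce all prizes above $2M$ to $2M$. This is harmless, because the tree we return will have value below $2M$ and hence contains all such vertices.

Let $\Lambda_0=\eps M/n$. Add $\Lambda_0$ to every edge cost, and raise every positive prize below $\Lambda_0$ to $\Lambda_0$. The resulting instance $I_1$ is $\Lambda_0$-separated, and $\opt(I_1)\le\opt+2\eps M$.

Put $m=\eps^{-4}$ and $\Lambda_i=2^{mi}\Lambda_0$. Let $J$ be the largest positive integer with $\Lambda_J\le\eps^4M$, or $J=0$ if there is none. For every sequence $\lambda_1,\dots,\lambda_J$ with
\[ \lambda_i\in\{2\Lambda_{i-1},\,4\Lambda_{i-1},\,\dots,\,2^m\Lambda_{i-1}\}, \]
do the following.
\begin{enumerate}
\item For $i=1,\dots,J$, obtain $I_{i+1}$ from $I_i$ by Theorem~\ref{thm:phase} at scale $\lambda_i$.
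\item In $I_{J+1}$, find a cheapest solution among the trees with at most $2^{2m+2}\eps^{-4}$ edges.
\item Lift it to $I_1$ and take a spanning tree.
\end{enumerate}
Return the tree of least value $\val$ that is found.

There are $m^J\le n$ sequences. Consecutive scales differ by a factor of at most $2^{2m}$, and the total prize is always $O(n^2\Lambda_0/\eps)$. By Theorem~\ref{thm:phase}(ii), all instances have $O(n\log n)$ vertices. Their costs and prizes are integer combinations of $\Lambda_0$ and the data of $I_1$, and have polynomial length. So the running time is polynomial for fixed $\eps$.

\subsection{The Approximation Guarantee}

We choose a good sequence inductively. Let $\Psi_i$, $N_i$ and $D_i$ refer to $I_i$. The minimizer at scale $\lambda$ is also a candidate at scale $\lambda/2$, so
\[ \Psi_i(\lambda)-\Psi_i(\lambda/2)\ge\lambda N_i(\lambda)/2. \]
Summing over the $m$ candidates for $\lambda_i$ shows that one of them has $\lambda_iN_i(\lambda_i)\le2\Psi_i(\Lambda_i)/m$. For this choice, Theorem~\ref{thm:phase}(iii) gives
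\begin{equation}\label{eq:step}
\opt(I_{i+1})\le\opt(I_i)-D_i+e_i,\qquad0\le e_i=O(\eps)\bigl(D_i+\Psi_i(\Lambda_i)\bigr)+O(\eps^{-3}\Lambda_i).
\end{equation}

Let $i<J$. In $I_{i+2}$, consider the edgeless subgraph formed by $r$ and the prized vertices. It has value zero. By Theorem~\ref{thm:phase}(ii) and $\lambda_{i+1}\ge\Lambda_i$, it has at most $1+\beta D_{i+1}/\Lambda_i$ components. Lifting it twice gives a subgraph of $I_i$ with no more components and with cost at most $\beta(D_i+D_{i+1})$. By Claim~\ref{cl:psi},
\[ \Psi_i(\Lambda_i)=O(D_i+D_{i+1}+\Lambda_i). \]
For the last phase we use $\Psi_J(\Lambda_J)\le\opt(I_J)+\Lambda_J$.

Let $\mathcal E=\sum_ie_i$. By~\eqref{eq:step}, both $\sum_iD_i$ and $\opt(I_J)$ are at most $\opt(I_1)+\mathcal E$. Also $\sum_{i=1}^J\eps^{-3}\Lambda_i=O(\eps M)$. Therefore
\[ \mathcal E=O(\eps)\bigl(\opt(I_1)+\mathcal E\bigr)+O(\eps M), \]
and for small $\eps$ this gives $\mathcal E=O(\eps M)$. Hence
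\[ \opt(I_{J+1})+\sum_iD_i\le(1+O(\eps))\,\opt. \]

In particular $\opt(I_{J+1})\le4M$. Every edge of $I_{J+1}$ costs at least $2^{-2m}\eps^4M$, so the enumeration finds an optimal tree of $I_{J+1}$. That tree has value at most $\beta\,\opt(I_{J+1})$. By Theorem~\ref{thm:phase}(i), its lift $T$ is connected, contains $r$, and satisfies
\[ c(T)+\beta\pen(T)\le\beta\Bigl(\opt(I_{J+1})+\sum_iD_i\Bigr)\le\beta\,(1+O(\eps))\,\opt. \]
Rescaling $\eps$ proves Theorem~\ref{thm:main}.

\begin{thebibliography}{99}
\small
\bibitem{AGHJM} A.~Ahmadi, I.~Gholami, M.~Hajiaghayi, P.~Jabbarzade, and M.~Mahdavi. Prize-collecting Steiner tree: a 1.79 approximation. \emph{STOC}, 2024. arXiv:2405.03792.
\bibitem{ABHK} A.~Archer, M.~Bateni, M.~Hajiaghayi, and H.~Karloff. Improved approximation algorithms for prize-collecting Steiner tree and TSP. \emph{SIAM J. Comput.} 40, 2011.
\bibitem{BGSW} D.~Bienstock, M.~X. Goemans, D.~Simchi-Levi, and D.~P. Williamson. A note on the prize collecting traveling salesman problem. \emph{Math. Program.} 59, 1993.
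\bibitem{BGRS} J.~Byrka, F.~Grandoni, T.~Rothvo\ss, and L.~Sanit\`a. Steiner tree approximation via iterative randomized rounding. \emph{J. ACM} 60, 2013.
\bibitem{CKT} Y.~Chen, S.~Khanna, and Z.~Tan. Query complexity of the metric Steiner tree problem. \emph{SODA}, 2023. arXiv:2211.03893.
\bibitem{DW} S.~E. Dreyfus and R.~A. Wagner. The Steiner problem in graphs. \emph{Networks} 1, 1971.
\bibitem{Fr} G.~N. Frederickson. Ambivalent data structures for dynamic 2-edge-connectivity and $k$ smallest spanning trees. \emph{SIAM J. Comput.} 26, 1997.
\bibitem{GORZ} M.~X. Goemans, N.~Olver, T.~Rothvo\ss, and R.~Zenklusen. Matroids and integrality gaps for hypergraphic Steiner tree relaxations. \emph{STOC}, 2012.
\bibitem{GW} M.~X. Goemans and D.~P. Williamson. A general approximation technique for constrained forest problems. \emph{SIAM J. Comput.} 24, 1995.
\bibitem{HM} D.~S. Hochbaum and W.~Maass. Approximation schemes for covering and packing problems in image processing and VLSI. \emph{J. ACM} 32, 1985.
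\bibitem{KZ} M.~Karpinski and A.~Zelikovsky. New approximation algorithms for the Steiner tree problems. \emph{J. Comb. Optim.} 1, 1997.
\bibitem{KOPRSV} J.~K\"onemann, N.~Olver, K.~Pashkovich, R.~Ravi, C.~Swamy, and J.~Vygen. On the integrality gap of the prize-collecting Steiner forest LP. \emph{APPROX}, 2017. arXiv:1706.06565.
\bibitem{RZ} G.~Robins and A.~Zelikovsky. Tighter bounds for graph Steiner tree approximation. \emph{SIAM J. Discrete Math.} 19, 2005.
\bibitem{TZ} V.~Traub and R.~Zenklusen. Local search for weighted tree augmentation and Steiner tree. \emph{SODA}, 2022. arXiv:2107.07403.
\end{thebibliography}

\appendix

\section{Partitioning Trees}

\begin{proof}[Proof of Fact A]
Split vertices so that the tree is rooted and binary, with all weights on leaves. Repeatedly take a lowest vertex whose subtree has weight at least $\theta$, and cut off that subtree as a piece. The vertex itself also stays behind, with weight zero. Each piece has weight at most $2\theta$. When the remaining weight drops below $\theta$, merge the remainder with the last piece, which it touches. Undoing the splitting gives the result.
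\end{proof}

\begin{proof}[Proof of Fact B]
Root the tree and proceed bottom-up. Mark a vertex when the edges below it that are not yet separated from it by a marked vertex cost at least $k\lambda/4$. This marks $O(c(\Gamma)/(k\lambda))$ vertices. Then mark the lowest common ancestor of every pair of marked vertices, which at most doubles their number.

Cut the tree at all marked vertices. This gives $O(1+c(\Gamma)/(k\lambda))$ segments, each of cost at most $3(k\lambda/4+\lambda)\le k\lambda$. A segment contains at most one marked vertex at its top. It contains at most one other, since marked vertices are closed under taking lowest common ancestors.

Each segment meets at most four others. Take a rooted spanning tree of their intersection graph, and repeatedly cut off a lowest subtree with at least $k/5$ nodes. Every group cut off is connected and has between $k/5$ and $k$ segments, and at most one smaller group remains. These groups are the blocks.
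\end{proof}

\end{document}
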